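\documentclass[a4paper,12pt]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\Z{{\mathbb Z}}
\newcommand\F{{\mathbb F}}
\newcommand\C{{\mathbb C}}
\newcommand\cH{{\mathcal H}}
\newcommand\cO{{\mathcal O}}
\newcommand\one{{\mathbf 1}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[A new family of affine designs]{A new family of affine designs with $m$ blocks per parallel class, $m$ not a prime power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $m\ge 4$ be the order of a Hadamard matrix. We construct infinitely many affine resolvable $2$-designs with $m$ blocks in each parallel class. In particular, taking $m=12$, the number of blocks in a parallel class of an affine design need not be a prime power. Equivalently, the Rao bound for orthogonal arrays of strength two is attained over alphabets whose size is not a prime power.
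\end{abstract}

\maketitle

\section{Introduction}
An {\it affine design} is a $2$-$(v,v/m,\lambda)$ design whose blocks fall into {\it parallel classes}, each a partition of the point set into $m$ blocks, in such a way that nonparallel blocks meet in exactly $v/m^2$ points. There are then $r=(v-1)/(m-1)$ parallel classes, and $\lambda=(v/m-1)/(m-1)$. The case $v=m^2$ is that of an affine plane of order $m$, and the case $m=2$ is equivalent to a Hadamard matrix of order $v$. We refer to \cite{BJL,S76} for background. As far as we know, all published examples have the parameters listed in the next theorem; see \cite{B21,BJL,S76}.

\begin{theorem}\label{thm:known}
An affine design with $v$ points and $m$ blocks per parallel class exists in the following cases:
\begin{itemize}
\item[(1)] $m$ is a prime power and $v=m^d$ with $d\ge2$.
\item[(2)] $m=2$ and $v\ge 4$ is the order of a Hadamard matrix.
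\end{itemize}
\end{theorem}

A conjecture attributed to Shrikhande \cite{S76} asserts that no other parameters occur. In particular it predicts that $m$ is always a prime power, which extends the prime power conjecture for planes. In this direction, Shrikhande \cite{S53} generalized the Bruck--Ryser theorem to affine designs; for instance, $m=6$ is impossible for every $v$.

In this paper we show that $m$ need not be a prime power. One step of our proof draws on the construction of Hadamard matrices by Leung, Momihara and Xiang \cite{LMX}. They take blocks built from cyclotomic classes and lines of a finite vector space, arrange that the errors in the character sums cancel, and place the blocks in an array whose border corrects the trivial character. In Section~\ref{sec:GH} we construct orthogonal designs over $\Z_m$ without signs, and from them generalized Hadamard matrices over $\Z_m$. In Section~\ref{sec:cyc} a scheme similar to theirs produces orthogonal partitions into $m$ parts. These two tools allow us to turn an affine design with possibly negative multiplicities into a genuine one. The plan of first solving a design problem over $\Z$ goes back to Graver and Jurkat \cite{GJ} and Wilson \cite{W73}, and the removal of negative multiplicities is in the spirit of Keevash \cite{K14}. Our main results are as follows.

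\begin{theorem}\label{thm:main}
Let $m\ge4$ be the order of a Hadamard matrix. Then for infinitely many $v$ there is an affine design with $v$ points and $m$ blocks per parallel class.
\end{theorem}

Numbering the blocks of each parallel class gives an equivalent statement about orthogonal arrays \cite{HSS}.

\begin{theorem}
Let $m\ge4$ be the order of a Hadamard matrix. Then for infinitely many $v$ there is an orthogonal array of strength two with $v$ runs, $m$ symbols and $(v-1)/(m-1)$ factors.
\end{theorem}

The first values covered that are not prime powers are
\[ m=12,\ 20,\ 24,\ 28,\ 36,\ 40,\ 44,\ 48,\ 52,\ 56,\ 60. \]
The numbers $v$ given by the proof are very large, and we obtain nothing about planes.

\section{The construction}\label{sec:con}

From now on $m$ is a multiple of $4$, $G$ is a multiplicative cyclic group of order $m$, and $\rho$ denotes an arbitrary nontrivial character of $G$. For a finite set $\Omega$, let $\one\in\C^\Omega$ be the all-one vector and $S_\Omega=\one^\perp$. We write $\C^k$ and $S_k$ when $\Omega=[k]=\{1,\dots,k\}$. All direct sums are orthogonal, and $J$ is an all-one matrix.

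A {\it $G$-matrix} has entries in $G\cup\{0\}$, and $\rho$ is applied to it entrywise, with $\rho(0)=0$. A $G$-matrix $A$ is a {\it $G$-basis} of a space $V$ if, for every $\rho$, the rows of $\rho(A)$ form an orthogonal basis of $V$. A $G$-basis of $\C^k$ without zeros is a {\it generalized Hadamard matrix}, and $k$ is then called a {\it GH order}. Products of GH orders are GH orders. If $k$ is a GH order, then normalizing and deleting the first row gives a $G$-basis of $S_k$ without zeros, and taking $\rho$ of order $2$ gives a Hadamard matrix of order $k$.

A {\it word} on $\Omega$ is a nonzero map $f:\Omega\to G\cup\{0\}$ taking all values of $G$ equally often. It is {\it full} if it has no zeros. The $m-1$ vectors $\rho(f)$ are orthogonal, and we denote their span by $S(f)$. A subspace is {\it full} if it is an orthogonal sum of spaces $S(f)$ with $f$ full. If $A$ is a $G$-basis of $V$, then
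\begin{equation}\label{eq:tensor}
S(f)\otimes V=\bigoplus_{a\text{ a row of }A}S(f\otimes a).
\end{equation}
Hence if $Z$ is full and $k$ is a GH order, then $Z\otimes\C^k$ and $Z\otimes S_k$ are full.

For a full word $f$ on $v$ points, let $A_f$ be the $(0,1)$ matrix recording the pairs on which $f$ agrees. The projection onto $S(f)$ is $(mA_f-J)/v$, and $S(f)\perp S(f')$ means that the fibres of $f$ and $f'$ meet in $v/m^2$ points. So if $S_v$ is full, the fibres of the words form an affine design. Our aim is therefore to find $v$ for which $S_v$ is full.

We first solve a signed version of the problem, using the following theorem.

\begin{lemma}[\cite{GJ}; see also \cite{GLL}]\label{lem:GJ}
Let $t<k<|\Omega|-t$. Suppose an integer combination of $k$-subsets of $\Omega$ covers every $t$-subset with total multiplicity zero. Then it is an integer combination of elements $\prod_{i=1}^{t+1}\bigl(1-(a_i\,a_i')\bigr)[E]$, where $|E|=k$ and the $(a_i\,a_i')$ are disjoint transpositions with $a_i\in E$, $a_i'\notin E$.
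\end{lemma}

Let $\Omega=[\nu]$. Call a $\pm1$ vector in $S_\Omega$ {\it balanced}. Suppose that $\Omega$ is divided into equal parts $E_0,\dots,E_3$, on each of which the balanced vector $x$ sums to zero. Negate $x$ on an even, respectively odd, number of $E_1,E_2,E_3$. This gives two orthogonal bases $Q,Q'$ of the same $4$-dimensional space, and we call $\{Q,Q'\}$ a {\it switch}. If a Hadamard matrix of order $m$ exists, then for each full word $c$ it provides an orthogonal basis $B(c)$ of $S(c)$ consisting of balanced vectors.

\begin{proposition}\label{prop:signed}
Let $m$ be the order of a Hadamard matrix, and let $\nu\ge 8m$ be divisible by $8$ and by $m$, with $\nu\equiv1\pmod{m-1}$. Let $B_0$ be an orthogonal basis of $S_\nu$ consisting of balanced vectors. Then there are full words $c_i,c_j'$ and switches $\{Q_l,Q_l'\}$ such that, as multisets of vectors taken up to sign,
\begin{equation}\label{eq:rel}
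B_0+\sum_iB(c_i)+\sum_lQ_l=\sum_jB(c_j')+\sum_lQ_l'.
\end{equation}
\end{proposition}

\begin{proof}
Put $r=(\nu-1)/(m-1)$ and $\lambda=(\nu/m-1)/(m-1)$. For any full word $c$, the matrix $(r-\lambda)I+\lambda J-rA_c$ is an integer-weighted graph with all degrees zero. By Lemma~\ref{lem:GJ} with $t=1$ and $k=2$, it is an integer combination of graphs $ab-a'b-ab'+a'b'$. Each of these equals $(1-(a\,a'))(1-(b\,b'))A_f$, where $f$ is a full word with $f(a)=f(b)$ and $f(a),f(a'),f(b')$ distinct. So there are integers $n_c$ with $\sum n_cA_c=(r-\lambda)I+\lambda J$. Then $\sum n_c=r$, and
\[ \sum_cn_c\sum_{x\in B(c)}x^\top x=\sum_cn_c(mA_c-J)=\nu I-J=\sum_{x\in B_0}x^\top x. \]

In the free abelian group on the balanced vectors, let $\Lambda$ be generated by the elements $[x]-[-x]$ and the differences $Q-Q'$ of switches. It remains to show that $\sum n_x x^\top x=0$ implies $\sum n_x[x]\in\Lambda$. Identify $x$ with the set on which it is $+1$, and let $d(a)$ and $d(a,b)$ be the total multiplicities of a point and a pair. The hypothesis gives $\sum n_x=0$ and $d(a)+d(b)=2d(a,b)$. Thus the vector $(d(a))_a$ has sum zero and entries of equal parity, so it is an integer combination of balanced vectors. Adding $[x]-[-x]$ changes this vector by $x$ and preserves the hypothesis. We may therefore assume that all $d(a)$, and hence all $d(a,b)$, vanish.

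Write $\phi_E$ for negation on $E$. By Lemma~\ref{lem:GJ} with $t=2$, it suffices to treat $\prod_{i=1}^3(1-\phi_{\{a_i,a_i'\}})[y]$, where $y$ is balanced and $y(a_i)=-y(a_i')$. Choose equal parts $E_0,\dots,E_3$, on each of which $y$ sums to zero, with $a_i\in E_i$ and $a_i'\in E_0$. Put $x=\phi_{E_1}\phi_{E_2}\phi_{E_3}y$ and $E_i'=(E_i\setminus\{a_i\})\cup\{a_i'\}$. Since $x(a_i)=x(a_i')$, each choice of $F_i\in\{E_i,E_i'\}$ gives a switch, and so $\prod_i(1-\phi_{F_i})[x]\in\Lambda$. The alternating sum over the eight choices is, up to sign,
\[ \prod_i(\phi_{E_i}-\phi_{E_i'})[x]=\prod_i(1-\phi_{\{a_i,a_i'\}})[y].\qedhere \]
\end{proof}

Next we turn \eqref{eq:rel} into an orthogonal decomposition on a larger set.

\begin{proposition}\label{prop:absorb}
Let $m$ be the order of a Hadamard matrix. Suppose that $\nu\ge8m$ is coprime to $m-1$ and that
\begin{itemize}
\item[(1)] $\nu$, $2\nu$, $\nu/2$, $\nu/8$ and $\nu/m$ are GH orders,
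\item[(2)] $S_\nu\otimes\C^\nu$ is full.
\end{itemize}
Then $S_v$ is full for $v=\nu^{2k+1}$ and all sufficiently large $k$.
\end{proposition}

\begin{proof}
Let $V=\C^\nu$, and let $P_1,\dots,P_k$ be copies of $P=[\nu]^2$. For $T\subseteq[k]$ let $Z_T$ be the tensor product of $S_{P_i}$ for $i\in T$ and $\langle\one\rangle$ for $i\notin T$. The space of functions on $[\nu]\times P_1\times\dots\times P_k$ is the sum of the {\it cells} $V\otimes Z_T$. Since $S_P=(S_\nu\otimes\one)\oplus(\C^\nu\otimes S_\nu)$, condition (2) and \eqref{eq:tensor} show that $\C^\nu\otimes Z_T$ is full for $T\ne\emptyset$. In particular, every cell with $T\neq\emptyset$ is full.

Suppose that $T\ne\emptyset$ and $i\notin T$. The space $Z=Z_T\oplus Z_{T\cup\{i\}}$ has the tensor factor $\C^{P_i}=\C^\nu\otimes\C^\nu$, so $Z=Z'\otimes\C^\nu$ with $Z'$ full. Thus $\one\otimes Z$ is full. If $x$ is balanced, write $[\nu]=[2]\times[\nu/2]$ according to the signs of $x$. For one further coordinate $P$ we have
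\[ \langle x\otimes\one\rangle\oplus(V\otimes S_P)=S_{[2]\times P}\oplus(\C^2\otimes S_{\nu/2}\otimes S_P). \]
As $2\nu^2$, $2\nu$, $\nu/2$ and $\nu^2$ are GH orders, the tensor product of this space with $Z$ is full. So $x\otimes Z$ becomes full after we add two whole cells, both involving a new coordinate reserved for this purpose. We call this {\it joining} $T$ and $T\cup\{i\}$ along $x$. For $x=\one$ no extra cells are needed.

By (2), $m-1$ divides $\nu-1$, so Proposition~\ref{prop:signed} applies. Call an orthogonal $\pm1$ basis of $V$ containing $\one$ a {\it Hadamard basis}. Kronecker products of Hadamard matrices and (1) show that each balanced vector and each $B(c)$ lies in a Hadamard basis. They also show that the two sides of a switch extend to Hadamard bases by a common set of vectors. We form a left list and a right list of Hadamard bases as follows.
\begin{itemize}
\item For each switch in \eqref{eq:rel}, put the extension of $Q_l$ on the left and that of $Q_l'$ on the right.
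\item For each other term $B$ of \eqref{eq:rel}, put one extension of $B$ in both lists. {\it Mark} the vectors of $B$ in the list opposite to the side of \eqref{eq:rel} on which $B$ occurs.
\end{itemize}
By \eqref{eq:rel}, the unmarked vectors of the two lists can be matched so that matched vectors agree up to sign.

Assign to each right basis a cell $\{a\}$ and to each left basis a cell $\{b,b'\}$, always using new coordinates. Split these cells according to their bases. For each matched pair, with vector $x$, take a new coordinate $e$ and consider the path
\[ \{a\},\quad\{a,e\},\quad\{e\},\quad\{e,b\},\quad\{e,b,b'\},\quad\{b,b'\}. \]
At the first, third and fifth steps, join along $x$. At the second and fourth steps, join along all other vectors of a Hadamard basis containing $x$. This uses up the four inner cells, together with the part belonging to $x$ of the two end cells.

The marked part belonging to a word $c$ is $S(c)\otimes Z_T$, which is full. The marked part belonging to $B_0$ is $S_\nu\otimes Z_{\{a\}}$. Its sum with $S_\nu\otimes Z_\emptyset$ is $S_\nu\otimes\C^{P_a}$, which is full by (2). What remains is the constant vector and a number of untouched cells, and these cells are full.
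\end{proof}

To obtain Theorem~\ref{thm:main}, we still have to find a suitable $\nu$. We do this in two steps.

\begin{theorem}\label{thm:GH}
There is a multiple $n$ of $m$, coprime to $m-1$, such that for every $k\ge1$ the number $kn^j$ is a GH order for all sufficiently large $j$.
\end{theorem}

\begin{theorem}\label{thm:nu}
There is an integer $\nu\ge8m$, coprime to $m-1$, satisfying conditions {\rm(1)} and {\rm(2)} of Proposition~\ref{prop:absorb}.
\end{theorem}

\section{Proof of Theorem~\ref{thm:GH}}\label{sec:GH}

We begin with two standard arrays. For commuting variables $x_i,x_i^*$ put $D(x_1)=(x_1)$ and, with $D=D(x_1,\dots,x_k)$,
\[ D(x_1,\dots,x_{k+1})=\begin{pmatrix}D&x_{k+1}I\\-x_{k+1}^*I&D^*\end{pmatrix}. \]
Then $D$ has order $2^{k-1}$ and $DD^*=D^*D=(\sum x_ix_i^*)I$.

For a prime power $q\equiv1\pmod m$, let $\chi:\F_q^*\to G$ be a surjective homomorphism, and put $\chi(0)=0$. Border $(\chi(a-b))_{a,b}$ with ones and a zero corner. This gives a $G$-matrix $C_q$ of order $q+1$ with $\rho(C_q)\rho(C_q)^*=qI$. It is Hermitian if $q\equiv1\pmod{2m}$.

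Let $\psi$ be a nontrivial additive character of the field in use. The next lemma replaces signs by values of $\psi$. Obtaining signs from quadratic Gauss sums is the idea behind \cite{dLD}.

\begin{lemma}\label{lem:phase}
Let $q$ be a prime power and let $(\epsilon_{ij})$ be an array of signs with at most $N$ negative entries. There are matrices $T_{ij}$ of order $q^{2N}$ over $\F_q$ with the following property. If the block matrix $(\epsilon_{ij}M_{ij})$ has Gram matrix $wI$, then $(M_{ij}\otimes\psi(\alpha T_{ij}))$ has Gram matrix $q^{2N}wI$ for all $\alpha\in\F_q^*$.
\end{lemma}

\begin{proof}
Choose $\delta$ with $X^2+X+\delta$ irreducible over $\F_q$. For $a,b\in\{0,1\}$, the form $aX^2+XY+b\delta Y^2$ is nondegenerate, and it is elliptic only when $a=b=1$. So all its Gauss sums equal $(-1)^{ab}q$. To each negative position $(i_0,j_0)$ attach a plane carrying this form, with $a=1$ exactly when $i=i_0$ and $b=1$ exactly when $j=j_0$. Add hyperbolic planes to reach dimension $2N$. We obtain forms $R_i+R_j'$ on $\F_q^{2N}$ with Gauss sums $\epsilon_{ij}q^N$. Completing the square gives
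\[ q^{-N}\sum_{\zeta}\psi\bigl(\alpha(R_i(\zeta)+R_j'(\zeta)+\zeta\cdot(\xi-\eta))\bigr)=\epsilon_{ij}\psi(\alpha T_{ij}(\xi,\eta)), \]
with $T_{ij}$ independent of $\alpha$. As a matrix in $\xi,\eta$, the left side is $q^NU_iU_j'$ with $U_i,U_j'$ unitary. The claim follows.
\end{proof}

The main step of this section is an analogue of $D(x,y)$ in which elements of $G$ take the place of signs.

\begin{proposition}\label{prop:OD}
There are multiples $z,c$ of $m$, coprime to $m-1$, and a matrix $\cO$ of order $z$ whose nonzero entries have the form $gx$, $gx^*$, $gy$ or $gy^*$ with $g\in G$, such that $\rho(\cO)\rho(\cO)^*=c(xx^*+yy^*)I$ for every $\rho$.
\end{proposition}

\begin{proof}
Fix a prime $q$ with $q\equiv1\pmod m$ and $q\equiv2\pmod{m-1}$. A {\it block} is a map $h:\F_q\to G\cup\{0\}$. Put $\hat h(\alpha)=\sum_u\rho(h(u))\psi(\alpha u)$. The block $h^*(u)=h(-u)^{-1}$, where $0^{-1}=0$, has the conjugate transform. Translating $h$ by $u$ multiplies $\hat h(\alpha)$ by $\psi(\alpha u)$.

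A {\it piece of weight $w$} is a square array, each nonzero entry of which is a block times one of $x,x^*,y,y^*$, such that replacing each $h$ by $\hat h(\alpha)$ gives Gram matrix $w(xx^*+yy^*)I$ for all $\rho$ and all $\alpha\ne0$. Its {\it shadow} is the matrix obtained for $\alpha=0$. Lemma~\ref{lem:phase} converts such an array with signs into a piece, by translating the blocks. We shall combine pieces whose shadows add up to a signed orthogonal matrix.

{\it Step 1: two pieces with opposite shadows.} For $a\in\F_q^*$ let $h_a^+$ be the block with a single nonzero value $1$, at $0$. Let $h_a^-(u)=h(u/a)$, where $h$ takes each value of $G\setminus\{1\}$ once and is zero elsewhere. Then $\hat h_a^\pm(0)=\pm1$. By Parseval's identity, for $\alpha\neq0$,
\[ \sum_a|\hat h_a^\pm(\alpha)|^2=\kappa_\pm,\qquad \kappa_+=q-1,\quad\kappa_-=q(m-1)-1. \]
Substitute the $2(q-1)$ elements $h_a^\pm x$, $h_a^\pm y$ into $D$, and apply Lemma~\ref{lem:phase} with some $N=N_0\ge1$. Replace the result $X$ by $\left(\begin{smallmatrix}0&X\\X^*&0\end{smallmatrix}\right)$. We get Hermitian pieces $X_\pm$ of weights $\kappa_\pm q^{2N_0}$ and shadows $\pm T_0$, where $T_0$ has entries in $\{0,x,x^*,y,y^*\}$ and the same support as $X_\pm$. Let $T=T_0\otimes J_{q^2}$, and let $t$ be its order. Then
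\[ \sum_{i,j}T_{ij}T_{ij}^*=t(q-1)q^{2N_0+2}(xx^*+yy^*). \]

{\it Step 2: the signed matrix.} Let $A=\Z_m^{2t}$, with basis $\sigma_1,\dots,\sigma_t,\tau_1,\dots,\tau_t$. For $\xi\in\mathrm{Hom}(A,G)$, let $T_\xi$ be the $A$-invariant matrix with entry $\xi(\sigma_i+\tau_j)T_{ij}$ at $(a-\sigma_i,a+\tau_j)$, for $a\in A$, and zeros elsewhere. These matrices and their adjoints commute. The difference of two distinct elements $\sigma_i+\tau_j$ has a coordinate $\pm1$, so the cross terms of $\sum_\xi\rho(T_\xi)\rho(T_\xi)^*$ cancel. Substituting all $T_\xi$ into $D$ therefore gives a matrix $M$ with Gram matrix
\[ wq^2(xx^*+yy^*)I,\qquad w=m^{2t}t(q-1)q^{2N_0}. \]
By construction $M$ is a sum of copies of $\pm T$ with disjoint supports, each having its rows and columns scaled by elements of $G$. Every row and every column meets $tm^{2t}$ of these copies.

{\it Step 3: equalizing the weights.} The block $\chi$ has $\hat\chi(0)=0$ and $|\hat\chi(\alpha)|^2=q$ for $\alpha\neq0$. Substitute $\omega$ copies each of $\chi x$ and $\chi y$ into $D$, and apply Lemma~\ref{lem:phase}. For all large $N$ this gives a piece of weight $\omega q^{2N+1}$ with zero shadow. Let $H_\pm$ and $H_0$ be these pieces for the positive integers $\omega=(w-\kappa_\pm q^{2N_0})/q$ and $\omega=wq$. We use a common $N$ with $q^{2N}\equiv1\pmod{m-1}$. Put $C=C_{q^{2N}}$, which is Hermitian.

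Apply Lemma~\ref{lem:phase}, with a single plane, to $D(X_\pm\otimes C\otimes I,\ I\otimes H_\pm)$. The result is a piece $Y_\pm$ of weight $wq^{2N+2}$. Its shadow is block diagonal with diagonal blocks $\pm T\otimes C$, and all entries coming from $H_\pm$ lie outside these diagonal blocks. Note that $H_0$ has the same weight, and that $M\otimes C$ has Gram matrix $wq^{2N+2}(xx^*+yy^*)I$.

{\it Step 4: assembling the pieces.} Choose $d$ with $L=(q^d-1)/(q-1)\ge tm^{2t}$. Introduce a {\it direction} for each copy of $\pm T$ in $M$, and $L-tm^{2t}$ further directions. Take disjoint copies of $M\otimes C$, indexed by a grid with these directions. The side of the grid is twice the order of $H_\pm$ in a direction of the first kind, and twice the order of $H_0$ in a further direction.

On each grid line in the direction of a copy of $\pm T$, place $Y_\pm$, scaled by elements of $G$, so that its shadow consists of the corresponding copies of $\pm T\otimes C$. On each grid line in a further direction, place a direct sum of copies of $H_0$ joining the rows of each half of the line to the columns of the other half. An entry with zero shadow joins two copies of $M\otimes C$ that differ exactly in its own direction. Hence no position receives two entries. Every row and column now belongs to exactly $L$ pieces, and the shadows add up to $I\otimes M\otimes C$.

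At each row and each column, label its $L$ pieces by $L$ pairwise independent linear forms on $\F_q^d$. Replace an entry $hx$ of a piece labelled $\ell$ at its row and $\ell'$ at its column by the matrix $(h(\ell'\eta-\ell\xi)x)_{\xi,\eta\in\F_q^d}$, and similarly for the other variables. Call the result $\cO$. Every nontrivial character of $\F_q^d$ is $\psi(\alpha\ell)$ for a unique label $\ell$ and a unique $\alpha\ne0$. So in the character bases $\rho(\cO)$ is $q^{d-1}$ times the direct sum of $\rho(I\otimes M\otimes C)$ and of all the pieces evaluated at all $\alpha\ne0$. This proves the identity, with $c=wq^{2N+2d}$. Finally, $c$ and the order $z$ of $\cO$ are multiples of $m$, and their prime factors divide $mq(q-1)(q^{2N}+1)$, which is coprime to $m-1$.
\end{proof}

Commuting normal matrices may be substituted for $x$ and $y$. Put $\cO_1=\cO$ and $\cO_{j+1}=\cO(\cO_j\otimes I,I\otimes\cO_j)$, with separate variables in the two arguments. Then $\cO_j$ has $2^j$ variables, its order is a power of $z$, and its Gram matrix is $c^j(\sum x_ix_i^*)I$. If $k$ of the variables are used and the others are set to zero, each row and column has $kc^j$ nonzero entries.

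We need three more lemmas. The first supplies blocks that are orthogonal to $\one$.

\begin{lemma}\label{lem:slot}
There are integers $z',w'$ coprime to $m-1$ and a $(0,1)$ matrix $P'$ of order $z'$ with line sums $w'$ having the following property. For $V=\langle\one\rangle\subset\C^{2m}$ and for $V=S_{2m}$, the space $\C^{z'}\otimes V$ has a $G$-basis with support $P'\otimes J_{\dim V\times 2m}$.
\end{lemma}

\begin{proof}
We first find a list of full words $u$ on $[2m]$, of length coprime to $m-1$, such that $\sum\rho(u)^*\rho(u)$ is a multiple of $F=(2mI-J)/(2m-1)$. Work over $R=\Z[\frac1{m(2m-1)}][G]/(\sum_g g)$. For a fixed $u$, the matrix $E=F-u^*u$ is Hermitian, with zero diagonal and zero line sums. The cycle space of $K_{2m,2m}$ minus a perfect matching is generated by $4$-cycles. Hence $E/2$ is an $R$-combination of matrices $\theta=(e_i-e_{i'})^\top(e_j-e_{j'})$ with $i,i',j,j'$ distinct.

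Applying $(1-(i\,i'))(1-(j\,j'))$ to $u^*u$, for a suitable $u$, gives $a\theta+(a\theta)^*$ with $a=(g-g')^*(h-h')$, for any prescribed $g\ne g'$ and $h\ne h'$ in $G$. These $a$ span $R$ over the coefficient ring, because $m=\sum_g(1-g)$ is a unit. Thus $F$ is a combination of matrices $u^*u$ with coefficients in $\Z[\frac1{m(2m-1)}]$, and the diagonal shows that the coefficients sum to $1$. Clear denominators, and then add the list of all full words a large multiple of $m-1$ times. This gives the desired list.

Now write $[2m]=\Z_{2m-1}\cup\{\infty\}$. Restriction to $\Z_{2m-1}$, followed by stretching the constants by $\sqrt{2m}$, is a real isometry $S_{2m}\to\C^{2m-1}$ commuting with translations and negation. It carries the translates of $\rho(u)$ to the rows of a circulant $x_u$. We have $x_u^*=x_{u'}$ with $u'(i)=u(-i)^{-1}$, and $\sum_ux_u^*x_u$ is scalar. Substitute the $x_u$ into a suitable $\cO_j$ and undo the isometry. This is the required $G$-basis for $V=S_{2m}$. For $V=\langle\one\rangle$, put the all-one row in the same positions.
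\end{proof}

A multiset of $W$-subsets of an $sW$-set is {\it regular} if it covers all points equally often, and {\it resolvable} if it is a sum of partitions.

\begin{lemma}\label{lem:res}
Let $s\ge3$, and let $\cH_0$ and $\cH\neq\emptyset$ be regular multisets of $W$-subsets of an $sW$-set. There is $\varepsilon>0$ with the following property. If $d_0,\dots,d_k$ are nonnegative integers, each at most $\varepsilon\Delta$, where $\Delta=d_1+\dots+d_k>0$, then $d_0\cH_0+\sum_{i\ge1}d_i\pi_i\cH$ is resolvable for some permutations $\pi_i$ of the points.
\end{lemma}

\begin{proof}
Work first modulo the group generated by the partitions. Let $a\ne b$ be points and $K$ a $(W-1)$-set avoiding them. The class of $[K\cup\{a\}]-[K\cup\{b\}]$ is the same for two disjoint sets $K$, since the difference is a difference of two partitions. As $s\geq3$, any two sets $K$ are disjoint from a third. So this class $\delta(a,b)$ does not depend on $K$, and $\delta(a,b)+\delta(b,o)=\delta(a,o)$. Fixing $o$, we see that $[B]-\sum_{a\in B}\delta(a,o)$ does not depend on $B$. A regular multiset is thus congruent to a multiple of a partition, and so it is an integer combination of partitions.

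Let $\Gamma$ be the symmetric group on the points. By symmetry, there is $b\geq1$ such that $b\sum_{\pi\in\Gamma}\pi\cH$ is a positive integer multiple of the sum of all partitions. Choose the $\pi_i$ greedily, so that the total weights given to the elements of $\Gamma$ differ by at most $\varepsilon\Delta$. Our multiset is then
\[ ab\sum_\pi\pi\cH+d_0\cH_0+\sum_\pi e_\pi\,\pi\cH, \]
with integers $a\ge(\Delta/|\Gamma|-\varepsilon\Delta)/b-1$ and $0\le e_\pi\le\varepsilon\Delta+b$. The first term contains every partition at least $a$ times. The others are integer combinations of partitions with coefficients $O(\varepsilon\Delta+1)$. Since $\Delta\ge1/\varepsilon$, all total coefficients are nonnegative when $\varepsilon$ is small.
\end{proof}

The last lemma is a variant of Craigen's weaving \cite{C95}.

\begin{lemma}\label{lem:weave}
Let $V\subseteq\C^Y$. Let $B$ be a $G$-basis of $\C^{sW}\otimes V$ whose rows have supports $E\times Y$, where $E$ runs $\dim V$ times through a multiset $\cH$ of $W$-sets. Suppose that $\sum_{i=1}^{s'}\pi_i\cH$ is resolvable. Suppose also that $P$ is a $(0,1)$ matrix of order $z_1$ with constant line sums, and that $\C^{z_1s}$ and $\C^{z_1s'}$ have $G$-bases $L$ and $L'$ with supports $P\otimes J_s$ and $P\otimes J_{s'}$. Then $\C^{z_1^2}\otimes\C^{sWs'}\otimes V$ has a $G$-basis with support $P\otimes P\otimes J$.
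\end{lemma}

\begin{proof}
Let $B'=\bigoplus_i\pi_iB$, and group its rows into classes of size $s$ according to the resolution. Start from $I_{z_1}\otimes I_{z_1}\otimes B'$. Multiply on the left by $L$, acting on the first factor and on the position of a row within its class. Multiply on the right by $L'$, acting on the second factor and on $i$. The rows remain an orthogonal basis of the same space. Each class covers each point of $[sW]$ exactly once. So an entry of the product consists of a single term where $P\otimes P$ is nonzero, and of no term elsewhere.
\end{proof}

\begin{proposition}\label{prop:n0}
There is a GH order $n_0$ which is divisible by $z$ and coprime to $m-1$.
\end{proposition}

\begin{proof}
For a prime $p\equiv1\pmod m$, the $m$ matrices $C_p+gI$, $g\in G$, have no zeros. Under $\rho$ they are commuting and normal, and their Gram matrices sum to $m(p+1)I$. Substitute them into a fixed $\cO_j$ with $2^j\geq m$. We get a $G$-basis $L_p$ with support $P\otimes J_{p+1}$. Here $P$, its order $z_1$ and its line sum $w_1=mc^j$ do not depend on $p$.

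Let $Y=[2m]^k$. Then $\C^Y=\bigoplus_{T\subseteq[k]}V_T$, where $V_T$ has the factor $S_{2m}$ at the coordinates in $T$ and $\langle\one\rangle$ elsewhere. By Lemma~\ref{lem:slot}, each $\C^{z'^k}\otimes V_T$ has a $G$-basis with support $P'^{\otimes k}\otimes J$. We now replace $P'^{\otimes k}$ by a pattern that does not depend on $k$.

Choose primes $p_1,\dots,p_m\equiv1\pmod{m(m-1)}$ whose sum is divisible by $2^mz_1^2z'^k$. Dirichlet's theorem allows this: use the residues $1,\dots,1,1-m$ at the primes dividing $m$, and $1,-1,\dots,1,-1$ at the other primes dividing $z_1z'$. Substitute the $C_{p_i}$, acting on separate tensor factors, into $\cO_j$, and tensor our bases with the result. Their common pattern now has order $z'^kz_1\prod(p_i+1)$ and line sum $W=w'^kc^j\sum p_i$. The number $\prod\frac{p_i+1}{2}$ is coprime to $m(m-1)$, so it divides $p+1$ for some prime $p\equiv1\pmod{m(m-1)}$. The order of the pattern then divides $(p+1)W$, and by taking direct sums we may assume that it equals $(p+1)W$.

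Take a large prime $p'\equiv1\pmod{m(m-1)}$, and apply Lemmas~\ref{lem:res} and~\ref{lem:weave} with $L_p$ and $L_{p'}$. Put $K=(p+1)W(p'+1)$ and $s=z_1^2$, and take $w_1^2$ copies of the result. For every $T$ we obtain a $G$-basis of $\C^{sw_1^2}\otimes\C^K\otimes V_T$ with support $(I_{w_1^2}\otimes P\otimes P)\otimes J$.

Let $\cH$ be the multiset of row supports of $I_{w_1^2}\otimes P\otimes P$. It does not depend on $k$. In the basis for $T$ it occurs $sd_T$ times, where $d_T=K\dim V_T/s$ is an integer. Moreover
\[ d_T\le\Bigl(1-\frac1{2m}\Bigr)^k\sum_{T'}d_{T'}. \]
So for large $k$, Lemma~\ref{lem:res} gives permutations with $\sum d_T\pi_T\cH$ resolvable. Apply $\pi_T$ to the first tensor factor of the basis for $T$, and unite these bases. We get a $G$-basis of $\C^N$, where $N=sw_1^2K|Y|$, whose rows fall into $N/s^2$ groups of the following form. A group consists of rows $f_{ab}$, $a,b\in[s]$, where $f_{ab}$ has support $E_a$, and $E_1,\dots,E_s$ is a partition into equal parts.

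For each group $\gamma$, the matrix $F_\gamma=\sum_{a,b}f_{ab}^*f_{ba}$ is a $G$-matrix without zeros. Under $\rho$ we have $F_\gamma F_{\gamma'}^*=0$ for $\gamma\neq\gamma'$, and $\sum_\gamma F_\gamma F_\gamma^*=(N/s)^2I$. As in Kharaghani's construction \cite{K85}, arranging the $F_\gamma$ in a Latin square gives a generalized Hadamard matrix. Its order $n_0=(w_1^2K|Y|)^2$ has the stated properties.
\end{proof}

We can now prove Theorem~\ref{thm:GH}. Given $k$, choose $j\geq1$ with $2^j\ge k$. Set $k$ variables of $\cO_j$ equal to $1$ and the others equal to $0$. This is a $G$-basis with $W=kc^j$ nonzero entries per line, and its order divides a power $s$ of $n_0$. Apply Lemmas~\ref{lem:res} and~\ref{lem:weave} to a direct sum of copies of it, with $P=(1)$, $|Y|=1$ and $s'$ a large power of $n_0$. We find that $kc^jn_0^i$ is a GH order for some $i$. In particular, $n_1=cn_0^{i_0}$ is a GH order for some $i_0$. Put $n=n_0n_1$. For every large $a$ there is $b\geq 0$ with $kn^{j+a}=kc^jn_0^i\cdot n_1^an_0^b$, and this is a GH order. \qed

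\section{Proof of Theorem~\ref{thm:nu}}\label{sec:cyc}

Fix $n$ as in Theorem~\ref{thm:GH}. An {\it $n$-number} is a divisor of a power of $n$. Call an $n$-number $v$ {\it admissible} if $S_v\otimes\C^{n^j}$ is full for some $j$, and hence for all large $j$. Every power of $m$ is admissible. Indeed, $S_{m^d}$ is a sum of spaces $\C^{m^i}\otimes S_G\otimes\one$, and $m^in^j$ is a GH order for large $j$.

Call an $n$-number $u$ {\it weakly admissible} if, for some $j$, the space $S_u\otimes\C^{n^j}$ is an orthogonal sum of spaces $S(f)$, where the words $f$ need not be full but the sizes of their supports are $n$-numbers.

\begin{lemma}\label{lem:dens}
If $u$ is weakly admissible, then $uv$ is admissible for every sufficiently large admissible $v$.
\end{lemma}

\begin{proof}
We first equalize the supports. Choose a large power $W$ of $n$ such that $W$ and all $W/|\mathrm{supp}\,f|$ are GH orders. Tensor with $\C^{n^i}$ for a large $i$. For each $f$, split $[n^i]$ into parts of size $W/|\mathrm{supp}\,f|$, and apply \eqref{eq:tensor} on each part. We may thus assume that all supports have size $W$, and that $s=un^j/W$ is a GH order with $s\ge3$. The supports form a regular multiset $\cH_0$, because the projection onto $S_u\otimes\C^{n^j}$ has constant diagonal.

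Let $A$ be the direct sum of $s$ generalized Hadamard matrices of order $W$, and let $\cH$ be its multiset of row supports. Write $S_v\otimes\C^h=\bigoplus S(c_i)$, where $h$ is a GH order and a power of $n$, and the $h(v-1)/(m-1)$ words $c_i$ are full. Then
\[ S_{uv}\otimes\C^{n^jh}=(S_u\otimes\C^{n^j}\otimes\one\otimes\C^h)\oplus\bigoplus_i\bigl(\C^{un^j}\otimes S(c_i)\bigr). \]
Decompose the first summand by \eqref{eq:tensor}, using a generalized Hadamard matrix of order $h$. Decompose the $i$th of the others using $\pi_iA$. The supports of the resulting words are the sets $E\times[v]\times[h]$ with $E\in h\cH_0+\sum_i\pi_i\cH$. For large $v$, Lemma~\ref{lem:res} makes this multiset resolvable.

Let $(g_{ab})$ be a generalized Hadamard matrix of order $s$. Replace each class $f_1,\dots,f_s$ of the resolution by the words $\sum_bg_{ab}f_b$, $a\in[s]$. These are full, and they decompose the same space orthogonally.
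\end{proof}

The base blocks in the next lemma are the cyclotomic classes of size $m-1$, each with zero adjoined. They form a classical difference family; see \cite{W72}.

\begin{lemma}\label{lem:cyc}
Let $q$ be a power of a prime divisor of $n$ with $q\equiv1\pmod{m-1}$, and let $k$ be a positive multiple of $m-1$. Then $q^km$ is weakly admissible.
\end{lemma}

\begin{proof}
Let $H\le\F_q^*$ have order $m-1$, and let $x_1,\dots,x_e$ represent its cosets. We use $H\cup\{0\}$ as a set of $m$ symbols, identified with $G$ by a fixed bijection, and regard words as partial functions to this set. Define
\[ h_i(x_ib)=b,\qquad h_i^*(-x_ib)=b^{-1}\qquad(b\in H\cup\{0\}), \]
where $0^{-1}=0$. For a nontrivial character $\eta$ of $H$ put $\varphi_\eta=\sqrt m\,\eta$, with $\eta(0)=0$. For the trivial character put $\varphi_\eta(0)=m-1$ and $\varphi_\eta(b)=-1$ for $b\in H$. These functions form an orthogonal basis of the zero-sum functions on the symbols, and each has squared norm $m(m-1)$.

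The Fourier transform of $\varphi_\eta(h_i)$ is $D_i(\alpha)=\sum_b\varphi_\eta(b)\psi(\alpha x_ib)$, and that of $\varphi_\eta(h_i^*)$ is its conjugate. The value $|D_i(\alpha)|$ depends only on the coset $\alpha x_iH$. So Parseval's identity gives
\[ D_i(0)=0,\qquad\sum_{i=1}^e|D_i(\alpha)|^2=mq\quad(\alpha\ne0). \]
Substitute the $h_i$ into $D$, and remove the signs by translations, using Lemma~\ref{lem:phase} with $N\ge1$. This gives an array $(h_{\sigma\tau})$ of order $t=2^{e-1}q^{2N}$. For $\sigma\in[t]$ and $a\in\F_q$, define a word on $[t]\times H\times\F_q$ by
\[ f_{\sigma,a}(\tau,b,y)=b\,h_{\sigma\tau}(y-a). \]
For $b\in H$ we have $\varphi_\eta(bb')=\eta(b)\varphi_\eta(b')$, so different $\eta$ give orthogonal vectors. For each $\eta$, the transformed array vanishes at $\alpha=0$ and has Gram matrix $WI$ at $\alpha\ne0$, where $W=mq^{2N+1}$. As this does not depend on $\eta$, we may pass from the basis $\varphi_\eta$ to the basis $\rho$ and obtain
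\begin{equation}\label{eq:bundle}
\langle\rho(f_{\sigma,a}),\rho'(f_{\sigma',a'})\rangle=W\,\delta_{\rho\rho'}\delta_{\sigma\sigma'}\Bigl(\delta_{aa'}-\frac1q\Bigr).
\end{equation}
These vectors span $\C^{[t]\times H}\otimes S_{\F_q}$. We call the $q$ words with a given $\sigma$ a {\it bundle}. The error $-W/q$ in \eqref{eq:bundle} will be cancelled by a border.

Let $|P_0|$ and $|P|$ be large powers of $n$, and consider $\F_q^k\times G\times P_0\times P$. Choose $L=(q^k-1)/(q-1)$ pairwise independent linear forms $\ell$ on $\F_q^k$. Then $S_{\F_q^k}$ is the sum of the pullbacks of $S_{\F_q}$ along these forms. Since $m-1$ divides $L$ and $t$ divides $|P|$, the pairs $(\ell,p)$ with $p\in P$ can be split into groups of $t(m-1)$ pairs with distinct $p$. Identify each group with $[t]\times H$. Pull the words back along $\ell$ on the layer $p$, constantly on $G$, and tensor them with the rows of a generalized Hadamard matrix on $P_0$. We obtain $L|P_0||P|/(m-1)$ bundles. They span $S_{\F_q^k}\otimes\one\otimes\C^{P_0\times P}$, and they satisfy \eqref{eq:bundle} with $W$ replaced by $W'=m^2q^{2N+k}|P_0|$.

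Split $P$ into parts $P'$ of size $mq^{2N-1}$. Since $|P_0|$ is large, $|\F_q^k\times P_0\times P'|$ is a GH order. By \eqref{eq:tensor}, $\C^{\F_q^k}\otimes S_G\otimes\C^{P_0\times P}$ is therefore the sum of $q^k|P_0||P|$ spaces $S(g)$, where each word $g$ lies over one part $P'$ and has support of size $W'/q$. There are more than twice as many words $g$ as bundles, and a bundle meets at most $t(m-1)$ parts. So for large $|P|$ we can greedily assign distinct words $g$ to the bundles, each with support disjoint from its bundle.

Adjoin $g$ to every word of its bundle. This adds $W'/q$ to the inner products within the bundle. The enlarged words thus have orthogonal spaces and supports of size $W'$, and they span the space of the bundle together with $S(g)$. With the unused words $g$, they decompose $S_{\F_q^k\times G}\otimes\C^{P_0\times P}$.
\end{proof}

For each prime $p\mid n$ fix $q_p=p^{a_p}\equiv1\pmod{m-1}$ with $a_p\geq1$. Let $E$ be a common multiple of the numbers $a_p(m-1)$ that exceeds the number of these primes. Then $n^{2E}=m^E\prod_pq_p^{k_p}$, where each $k_p$ is a positive multiple of $m-1$. By Lemma~\ref{lem:cyc}, $n^{2E}$ is a product of weakly admissible numbers. Starting from a large power $m^d$ and applying Lemma~\ref{lem:dens} repeatedly, we see that $m^dn^{2Ea}$ is admissible for all $a\geq0$.

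By Theorem~\ref{thm:GH} we can choose such a number $\nu_0$ for which $\nu_0$, $2\nu_0$, $\nu_0/2$, $\nu_0/8$, $\nu_0/m$ and $\nu_0/n$ are GH orders. Let $S_{\nu_0}\otimes\C^{n^j}$ be full, and put $\nu=\nu_0^b$ with $b\geq j+2$. Condition (1) of Proposition~\ref{prop:absorb} holds. The space $S_\nu\otimes\C^\nu$ is a sum of spaces $S_{\nu_0}\otimes\C^{\nu_0^i\nu}\otimes\one$, and each $\nu_0^i\nu/n^j=(\nu_0/n)^j\nu_0^{i+b-j}$ is a GH order. Hence condition (2) holds as well. This proves Theorem~\ref{thm:nu}, and Theorem~\ref{thm:main} follows from Proposition~\ref{prop:absorb}. \qed

\medskip

It remains to decide exactly which $m$ occur. A Hadamard matrix of order $m$ was needed only for the bases $B(c)$ in Section~\ref{sec:con}, and we expect Theorem~\ref{thm:main} to hold for all multiples of $4$. Odd $m$ seems to need a new idea: then $v$ must be odd, whereas our arrays have even order. We leave open whether an affine design exists for $m=10$ or $m=15$.

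\end{document}
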